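\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fj}{{\mathfrak j}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Supp}{\operatorname{Supp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theom}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\begin{document}

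\title[Degrees of saturated algebras]
{Optimal degree bounds for saturated algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A saturated algebra on a weak log Fano fibration of dimension $n$ and
weighted volume $\W$ is finite over the subalgebra generated in degrees
at most $e^n/\W$. No torus action is assumed, and the bound is attained
in every dimension. Finite generation persists when the boundary
degenerates as the degree grows, and we find the exact admissible rate.
\end{abstract}

\maketitle

\section*{Introduction}

The FGA conjecture of Shokurov predicts that a bounded algebra of
rational functions is finitely generated if it is asymptotically
saturated with respect to a weak log Fano fibration. He proved it up to
dimension two \cite{Sho}. Ambro \cite{Amb} settled the toric case, and
showed that only finitely many maps to $\Proj$ occur there. The basic
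examples, section rings of divisors, are finitely generated by
\cite{BCHM}. These results do not say in which degrees the generators
lie, or how much saturation is needed. We address both questions, for
arbitrary weak log Fano fibrations.

The answers involve a single number. If $(X/S,B)$ is a weak log Fano
fibration and $n=\dim X$, put
$$
d(X/S,B)=\frac{e^n}{\W(X/S,B)},
$$
where $\W$ is the weighted volume of Sun and Zhang \cite{SZ}. For $X=S$
this is $n^n/\widehat{\vol}$, where $\widehat{\vol}$ is the infimum of
the normalized volumes \cite{Li} of $(X,B)$ at its closed points.

Let $\cL=\bigoplus_{i\ge0}\cL_i$ be a functional algebra on $X/S$, with
mobile b-divisors $\mathbf M_i$ and normalization $\bar\cL$. We call
$\cL$ {\em saturated at level $i$} if
$$
\pi_*\cO_X\bigl(\lceil \mathbf A(X,B)+\tfrac ji\mathbf M_i\rceil\bigr)
\subseteq\bar\cL_j\qquad(0<j<i),
$$
and {\em saturated} if this holds at all levels (see
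Definition~\ref{satdef}). An asymptotically saturated algebra has a
saturated truncation $\bigoplus_i\cL_{Ii}$.

\begin{theom}\label{main}
Let $(X/S,B)$ be a weak log Fano fibration, $n=\dim X$ and
$d=d(X/S,B)$.
\begin{itemize}
\item[(1)] If $\cL$ is a saturated functional algebra, then $\cL$ and
$\bar\cL$ are finite modules over the subalgebra generated by the
$\cL_i$ with $i\le d$. This bound is attained for all positive integers
$n$ and $d$.
\item[(2)] For $\cL$ as in (1), the $\cO_S$-algebra $\bar\cL$ is
generated in degrees at most $(n+1)d$.
\item[(3)] Suppose that $(X/S,B)$ is toric, and $S$ is affine with a
torus fixed point. Then the bounded invariant asymptotically saturated
algebras define at most $(2d)^{C_nd}$ maps
$X\dashrightarrow\Proj(\bar\cL)$, up to isomorphism. Here $C_n$ depends
only on $n$.
\end{itemize}
\end{theom}

Part (1) contains the finite generation predicted by Shokurov. Its proof
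treats one level at a time, so the log pair may change with the level.

\begin{theom}\label{moving}
Let $\cL$ be a functional algebra on $X/S$. Suppose that for every
sufficiently large $q$ it is saturated at level $q$ with respect to some
weak log Fano fibration $(X_q/S,B_q)$, birational to $X$ over $S$, with
$$
q\cdot\W(X_q/S,B_q)>e^n .
$$
Then $\cL$ is finitely generated. In every dimension, this becomes false
if $>$ is replaced by $\ge$.
\end{theom}

For an illustration, take a convex body $\square\subset\R^n$, and let
$\delta_j$ be the distance between $j\square$ and
$\Z^n\setminus j\square$. By \cite{Amb}, $\square$ is a rational polytope
if the $\delta_j$ are bounded away from zero. Theorem~\ref{moving} shows
that $j^{1/n}\delta_j\to\infty$ is enough, and the exponent $1/n$ cannot
be increased (Examples~\ref{bodies} and~\ref{exponent}).

We do not know whether the factor $n+1$ in Theorem~\ref{main}(2) is
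necessary, and we prove the count (3) only in the toric case. It is
optimal up to a logarithm in the exponent. There is no degree bound if
$-(K+B)$ is only nef, as torsion divisors on an elliptic curve show.

The closest earlier estimate is due to Xu and Zhuang \cite{XZ21}: the
index of a $\Q$-Cartier Weil divisor on a klt germ is at most
$n^n/\widehat{\vol}$. This corresponds to the section ring of such a
divisor in Theorem~\ref{main}(1). Fan and Wang \cite{FW} prove
boundedness up to special degeneration when $\W$ and the nonzero
coefficients of $B$ are bounded below.

Our main tool is Theorem~\ref{key}, an analogue for rational functions
of Minkowski's convex body theorem. Its proof does not use the existence
of flips or minimal models, but it borrows several ideas. Jets at a
smooth point are counted as in Fujita's volume bound \cite{Fuj}, and
initial terms are used as in \cite{dFEM}. The passage from a filtration
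to a valuation follows \cite{JM} and \cite{XZ20}. For toric data the
statement is akin to Ehrhart's volume conjecture. Positivity of direct
images was applied to that problem in \cite{BB} and, to our knowledge,
together with vanishing orders at a point, in the solution announced by
OpenAI in 2026.

Section 1 fixes the definitions, and Section 2 proves Theorem~\ref{key}.
Theorem~\ref{moving} and the examples are in Section 3. The proof of
Theorem~\ref{main} is completed in Section 4.

\section{Preliminary}

We work over $\C$. Theorems~\ref{main}(1), (2) and~\ref{moving} can be
checked on a finite affine cover of $S$, so we assume from now on that
$S$ is affine.

\subsection{Log pairs and valuations}

A {\em log pair} $(X,B)$ is a normal variety with a $\Q$-divisor, not
necessarily effective, such that $K+B$ is $\Q$-Cartier. A {\em geometric
valuation} of $X$ is a positive real multiple of $\ord_E$, where $E$ is a
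prime divisor on a normal variety which is proper and birational over
$X$. Its log discrepancy is denoted $a(v)=a_{X,B}(v)$, and is homogeneous
in $v$. Put
$$
H(X,B)=\{g\in\C(X);\ v(g)+a(v)>0\text{ for all geometric }v\}.
$$
For a section $F$ of a line bundle, $(F)$ is its zero divisor and $v(F)$
is the value of $v$ on a local equation. The value of $v$ on a set of
sections or functions is the minimum of its values on the elements.

\begin{lem}\label{val}
Let $(X,B)$ be a log pair.
\begin{itemize}
\item[(i)] If $X$ is smooth and $\Supp B$ has simple normal crossings,
then $H(X,B)=H^0(X,\lceil-B\rceil)$. If moreover the coefficients of $B$
are at most $1-\epsilon$, with $0<\epsilon\le1$, then
$a_{X,B}\ge\epsilon\, a_{X,0}$.
\item[(ii)] Let $Z\to X$ be proper, surjective and generically finite,
with $Z$ normal, and let $K_Z+B_Z$ be the pullback of $K+B$. Geometric
valuations of $Z$ restrict to geometric valuations of $X$ with the same
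log discrepancy, and all geometric valuations of $X$ arise in this way.
\item[(iii)] Let $\nu$ be a geometric valuation of $X\times\A^1$, let $u$
be the coordinate of $\A^1$, and let $v=\nu|_{\C(X)}$. Then $v$ is
geometric or trivial, and
$a_{X\times\A^1,B\times\A^1}(\nu)\ge a(v)+\nu(u)$. Here $a(v)=0$ if $v$ is
trivial.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) holds because a reduced simple normal crossings divisor is log
canonical. For (ii), see the proof of \cite[Proposition 5.20]{KM}. The
first claim of (iii) is \cite[Lemma 4.1]{BHJ}. If $v$ is proportional to
$\ord_E$, with $E\subset X'$, the center of $\nu$ on $X'\times\A^1$ lies
over the generic point of $E$. There the divisor $E\times\A^1+(u)$ is log
canonical, which is the inequality. If $v$ is trivial, use $(u)$ alone.
\end{proof}

A {\em weak log Fano fibration} $(X/S,B)$ consists of a proper morphism
$\pi\colon X\to S$ with $\pi_*\cO_X=\cO_S$ and a Kawamata log terminal
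(klt) pair $(X,B)$, with $B\ge0$ and $n=\dim X\ge1$, such that
$$
L=-(K+B)
$$
is $\pi$-nef and $\pi$-big. Then $H(X,B)=\cO(S)$. By the base point free
theorem \cite[Theorem 3-1-1, Remark 3-1-2]{KMM}, we may fix $r\ge1$ such
that $rL$ is Cartier and globally generated. The letters $m,m_0,m_1$ denote
positive multiples of $r$, and $R_m=H^0(X,mL)$. Pullbacks of $L$ are again
denoted by $L$.

\subsection{Functional algebras}

A {\em functional algebra} on $X/S$ is a graded subalgebra
$\cL=\bigoplus_{i\ge0}\cL_i\tau^i$ of $\C(X)[\tau]$ such that
$\cL_0=\cO(S)$ and each $\cL_i$ is a finite $\cO(S)$-module. It is {\em
bounded} if $\cL_i\subseteq H^0(X,iD)$ for some divisor $D$ and all $i$.
Set
$$
h_i(v)=v(\cL_i),\qquad
\bar\cL_i=\{g\in\C(X);\ v(g)\ge h_i(v)\text{ for all geometric }v\},
$$
with $h_i=+\infty$ if $\cL_i=0$. The multiplicity of $\mathbf M_i$ at $E$
is $-h_i(\ord_E)$, and that of $\mathbf A(X,B)$ is $a(\ord_E)-1$. So the
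condition from the introduction reads as follows.

\begin{defn}\label{satdef}
$\cL$ is {\em saturated at level $i$} with respect to $(X/S,B)$ if, for
$0<j<i$, every $g\in\C(X)^\times$ with
$$
v(g)+a(v)>\tfrac ji\,h_i(v)\quad\text{for all geometric }v
$$
belongs to $\bar\cL_j$. The condition is empty if $\cL_i=0$.
\end{defn}

\begin{lem}\label{finite}
Let $q_0\ge1$, and suppose that $h_i/i\ge\min_{1\le j\le q_0}h_j/j$ for
all $i\ge1$. Then $\cL$ and $\bar\cL$ are finite modules over the
subalgebra $\cL'$ generated by $\cL_0,\dots,\cL_{q_0}$.
\end{lem}

\begin{proof}
We may assume $\cL\ne\cL_0$. Let $Q=q_0!$. On some resolution $X'$ of
$X$, the module $\cL'_Q$ generates an invertible sheaf $\cO(M)$. If
$g\in\bar\cL_i$, then $v(g^Q)\ge i\,v(\cL'_Q)$ for all geometric $v$, so
$g^Q\in H^0(X',iM)$. The ring $\bigoplus_iH^0(X',iM)\tau^{Qi}$ is finite
over $\cO(S)[\cL'_Q\tau^Q]$. Hence $\bar\cL$ lies in the integral closure
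of $\cL'$ in the finitely generated field $\C(X)(\tau)$, which is a finite
$\cL'$-module.
\end{proof}

\subsection{The weighted volume}

Let $v$ be a geometric or trivial valuation of $X$ whose center on $S$ is
a closed point. For $\mu\in\R$, the subspace $\{v\ge\mu\}$ of $R_m$ has
finite codimension. The {\em weights} of $v$ on $R_m$ are the numbers
$\mu$, counted with multiplicity $\dim\{v\ge\mu\}/\{v>\mu\}$. The weights
on a subspace form a submultiset of the weights on the whole space. Put
$$
\Phi_m(v)=\sum_{\mu\text{ weight on }R_m}e^{-\mu/m},\qquad
\W(v)=e^{a(v)}\liminf_m\frac{\Phi_m(v)}{m^n},
$$
where $\liminf_m$ means $\sup_{m_0}\inf_{m_0|m}$.

\begin{defn}
$\W(X/S,B)$ is the infimum of $\W(v)$ over all such $v$.
\end{defn}

This is the invariant of \cite{SZ} (see \cite{HMQ} for pairs, where it is
multiplied by $n!$), taken over all closed points of $S$. We use only the
formula above. Allowing more valuations in the infimum would not affect
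the validity of our upper bounds.

If $X=S$, then $\W(v)=e^{a(v)}\vol(v)$. Minimizing over the multiples of
$v$ gives $(e/n)^na(v)^n\vol(v)$. This explains the formula
$d=n^n/\widehat{\vol}$.

\begin{lem}\label{pos}
$\W(X/S,B)>0$.
\end{lem}

\begin{proof}
Take a log resolution $X'$ of $(X,B)$ which is open in a smooth projective
variety $\bar X'$, and a very ample divisor $D$ on $\bar X'$. Since $L$ is
$\pi$-big, there is $0\ne\sigma\in H^0(X',m_0L-D)$ for some $m_0$. The
nonzero elements of $U_k=\sigma^kH^0(\bar X',kD)\subseteq R_{km_0}$ have
multiplicity $O(k)$, uniformly at all points of $X'$. On a smooth variety,
$v(F)\le a_{X',0}(v)\max_x\mult_xF$. By Lemma~\ref{val}(i), there is
$m_1>m_0$ such that $v(F)\le km_1a(v)$ for all $v$, all $k\ge1$ and
$0\ne F\in U_k$.

Given $v$, choose $\sigma'\in R_{m_1-m_0}$ with $v(\sigma')=0$. The subspace
$\sigma'^kU_k$ of $R_{km_1}$ has dimension at least $k^n/n!$, and its
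weights are at most $km_1a(v)$. So $\W(v)\ge1/(n!\,m_1^n)$.
\end{proof}

\section{A Minkowski theorem for rational functions}

We need a global form of the restriction theorem for multiplier ideals.
The proof is the standard one (cf.~\cite[Section 9.5]{Laz}).

\begin{lem}[Extension]\label{ext}
Let $Z\to T$ be a proper surjective morphism with $T$ affine, and let
$(Z,B_Z)$ be a log pair such that $L=-(K_Z+B_Z)$ is nef and big over $T$.
Fix $c\in(0,1)\cap\Q$ and $m$ with $mL$ Cartier. For
$0\ne F\in H^0(Z,mL)$ write
$$
H(F)=H\bigl(Z,B_Z+\tfrac cm(F)\bigr)\subseteq H(Z,B_Z).
$$
Let $C\ni0$ be a smooth curve and let
$(F_t)\in H^0(Z,mL)\otimes\cO_{C,0}$ satisfy $F_0\ne0$. Then every
$G_0\in H(F_0)$ is the value at $0$ of some
$(G_t)\in H(Z,B_Z)\otimes\cO_{C,0}$ such that $G_t\in H(F_t)$ for general
$t\in C$.
\end{lem}

\begin{proof}
Replace $Z$ by a log resolution which is projective over $T$. Shrink $C$
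so that it is affine, $(F_t)$ is regular, and $K_C$ and $0$ are principal
divisors. Let $\Gamma$ be $\frac cm$ times the divisor of $(F_t)$ on
$Z\times C$, and let $Z_0=Z\times0$. Take a projective log resolution
$\rho\colon Y\to Z\times C$ of $B_Z\times C$, $\Gamma$ and $Z_0$, and write
$$
K_Y+Y_0+\Theta=\rho^*(K_{Z\times C}+Z_0+B_Z\times C+\Gamma),
$$
where $Y_0$ is the proper transform of $Z_0$. It is not a component of
$\Theta$, because $F_0\ne0$. We have
$$
\lceil-\Theta\rceil-Y_0\sim_\Q K_Y+\{\Theta\}+(1-c)L .
$$
By Kawamata--Viehweg vanishing over $T\times C$, the map
$$
H^0(Y,\lceil-\Theta\rceil)\to H^0(Y_0,\lceil-\Theta|_{Y_0}\rceil)
$$
is onto. Its target is $H(F_0)$, by adjunction and Lemma~\ref{val}(i).
Since $\rho_*\Theta\ge B_Z\times C$, its source lies in
$H(Z,B_Z)\otimes\cO(C)$. Let $(G_t)$ be a lift of $G_0$. For general $t$,
$(Y_t,\Theta|_{Y_t})$ is a crepant log resolution of
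$(Z,B_Z+\frac cm(F_t))$, and $G_t$ is a section of
$\lceil-\Theta|_{Y_t}\rceil$. Thus $G_t\in H(F_t)$.
\end{proof}

\begin{thm}\label{key}
Let $(X/S,B)$ be a weak log Fano fibration, let $f\in\C(X)^\times$, and let
$q>d(X/S,B)$ be an integer. For every geometric valuation $w$, there are an
integer $0<j<q$ and $g\in\C(X)^\times$ such that
$$
w(g)\le\tfrac jq\,w(f),\qquad
v(g)+a(v)>\tfrac jq\,v(f)\quad\text{for all geometric }v.
$$
\end{thm}

The conclusion is impossible for $q=1$, so the theorem includes the
inequality $d(X/S,B)\ge1$.

\begin{proof}
For $j\in\Z$, let $V_j=H(X,B+\frac jq\operatorname{div}f)$. These are finite
$\cO(S)$-modules, with $V_0=\cO(S)$ and $V_{j+q}=fV_j$. We assume that
\begin{equation}\label{hyp}
w(g)>\tfrac jq\,w(f)\qquad\text{for }g\in V_j,\ 0<j<q,
\end{equation}
and prove that $q\,\W(X/S,B)\le e^n$. Fix a nonempty smooth affine open set
$X^\circ\subseteq X\setminus\Supp B$ on which $f$ is a unit. All elements
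of $V_j$ are regular on $X^\circ$.

\medskip
{\em Step 1: A cyclic cover.}
Let $z$ be a variable and $u=fz^q$. Regard $u$ as the coordinate of $\A^1$,
and let $Z$ be the normalization of $X\times\A^1$ in $\C(X)(z)$. It contains
$Z^\circ=X^\circ\times\{z\ne0\}$, which is \'etale over $X\times\A^1$. Let
$K_Z+B_Z$ be the pullback of $K_{X\times\A^1}+B\times\A^1$. Then $(Z,B_Z)$
has positive log discrepancies, $B_Z$ is zero on $Z^\circ$, and
$-(K_Z+B_Z)=L$ is nef and big over $T=S\times\A^1$.

The group $\C^*$ acts on $(Z,B_Z)$ by scaling $z$. Therefore the spaces
$$
H=H(Z,B_Z)\subseteq\cO(X^\circ)[z^{\pm1}],\qquad
A_m=H^0(Z,mL)=\bigoplus_jA_m^j
$$
are graded by the degree in $z$. The valuation $\ord_z$, trivial on $\C(X)$,
has log discrepancy $q$. Hence $A_m$ lives in degrees $j\ge0$, and $H$ in
degrees $j>-q$. For a prime divisor $E$ over $X$, an extension $\nu$ of
$\ord_{E\times\A^1}$ satisfies $\nu(z)=-\ord_E(f)/q$ and
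$a(\nu)=a(\ord_E)$. It follows that
\begin{equation}\label{graded}
H\subseteq\bigoplus_{j>-q}V_jz^j .
\end{equation}

\medskip
{\em Step 2: An invariant limit of evaluations.}
We may assume $w=\ord_E$. Choose finitely many nonzero generators $g$ of the
modules $V_j$, $0<j<q$. Choose a quasi-projective resolution $X'$ of $X$ which
contains $E$, and on which the corresponding functions $g^q/f^j$ define
morphisms to $\mathbb P^1$. By \eqref{hyp}, they vanish at every point of $E$.
Take a smooth curve $C\ni0$ and a morphism $\gamma\colon C\to X'$ with
$\gamma(0)\in E$, mapping $C\setminus0$ into the preimage of $X^\circ$. Let
$s\in S$ be the image of $\gamma(0)$. Then
$$
q\ord_0(g\circ\gamma)\ge j\ord_0(f\circ\gamma)+1
$$
for the chosen generators. Hence this holds for all $g\in V_j$ and all $j$
not divisible by $q$. After a base change with ramification index $q^2$ at
$0$, there is $p\in\Z$ with
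$$
\ord_0(f\circ\gamma)=qp,\qquad
\ord_0(g\circ\gamma)\ge jp+q\quad(g\in V_j,\ q\nmid j).
$$
Shrink $C$, and lift $\gamma$ to $\zeta\colon C\setminus0\to Z^\circ$ by
choosing for $z\circ\zeta$ a function of order $1-p$ at $0$. Along $\zeta$,
the function $u$ has order $q$. For $q\nmid j$, the elements of $V_jz^j$ have
order at least $q+j$. Finally, $V_{qi}z^{qi}=u^i\cO(S)$. So \eqref{graded}
shows that for $G=\sum g_jz^j\in H$, the function $G\circ\zeta$ is regular at
$0$, with value
$$
\xi(G):=g_0(s).
$$
The linear form $\xi\colon H\to\C$ is $\C^*$-invariant, and $\xi(1)=1$.

\medskip
{\em Step 3: Two degenerations.}
For $k\ge0$, let $I_{m,k}\subseteq A_m$ consist of the values $F_0$ of those
$(F_t)\in A_m\otimes\cO_{C,0}$ for which $\mult_{\zeta(t)}F_t\ge k$ for
general $t$. This requirement amounts to $\binom{n+k}{n+1}$ linear equations
over $\C(C)$. If $U\subseteq A_m$ is a subspace of larger dimension, they have
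a solution in $U\otimes\cO_{C,0}$ with $F_0\ne0$. So $I_{m,k}$ has codimension
at most $\binom{n+k}{n+1}$.

Let $\fm\subset\cO(T)$ be the ideal of $(s,0)$. If $h_1,\dots,h_k\in\fm$ and
$F\in A_m$, the family $F\prod_i(h_i-h_i(\zeta(t)))$ shows that
$Fh_1\cdots h_k\in I_{m,k}$.

Let $J_{m,k}$ be the graded subspace spanned by the components of highest
$z$-degree of the elements of $I_{m,k}$. It has the same codimension as
$I_{m,k}$, since the degrees are bounded below. We obtain
\begin{equation}\label{J}
\begin{gathered}
\dim A_m/J_{m,k}\le\binom{n+k}{n+1},\qquad \fm^kA_m\subseteq J_{m,k},\\
J_{m,k}\,J_{m',k'}\subseteq J_{m+m',k+k'}.
\end{gathered}
\end{equation}

Fix $c\in(0,1)\cap\Q$, put $\lambda=(n+1)/c$, and suppose that
$k=\lambda m$ is an integer. In the notation of Lemma~\ref{ext}, we claim that
\begin{equation}\label{kill}
\xi(H(F))=0\qquad\text{for }0\ne F\in I_{m,k}\cup J_{m,k}.
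\end{equation}

First let $F=F_0\in I_{m,k}$, with $(F_t)$ as in the definition. Extend
$G_0\in H(F_0)$ by Lemma~\ref{ext}. For general $t$, the valuation
$\mult_{\zeta(t)}$ has log discrepancy $n+1$, so
$$
\mult_{\zeta(t)}G_t>\frac{ck}m-(n+1)=0 .
$$
Thus $G_t(\zeta(t))=0$. Letting $t\to0$, Step 2 gives $\xi(G_0)=0$.

Now let $F=\sum_jF^j\in J_{m,k}$, with $F^j$ of degree $j$. Choose
$P_j\in I_{m,k}$ equal to $F^j$ up to terms of lower degree. The family
$F_t=\sum_jt^jP_j(z/t)$ is polynomial in $t$, and $F_0=F$. For $t\ne0$, $F_t$ is
a $\C^*$-translate of an element of $I_{m,k}$. Since $\xi$ is invariant,
$\xi(H(F_t))=0$ for general $t$. Extending any $G_0\in H(F)$ by
Lemma~\ref{ext}, we get $\xi(G_0)=\lim\xi(G_t)=0$. This proves \eqref{kill}.

In particular, $1\notin H(F)$ for $0\ne F\in J_{m,\lambda m}$. That is,
$(Z,B_Z+\frac cm(F))$ has a nonpositive log discrepancy.

\medskip
{\em Step 4: There is a geometric valuation $\nu$ of $Z$ with $\nu(\fm)>0$ and}
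\begin{equation}\label{line}
\nu(J_{m,k})\ge k+m(a(\nu)-\lambda)\qquad\text{for all }m,k.
\end{equation}

For a geometric valuation $\nu$ and $\theta\in\Q_{\ge0}$, put
$$
\varphi_\nu(\theta)=\inf\{\nu(J_{m,\theta m})/m;\ \theta m\in\Z\}.
$$
By \eqref{J}, this is also the limit over sufficiently divisible $m$, and
$\varphi_\nu$ is convex. Since $mL$ is globally generated, we also have
$0\le\varphi_\nu(\theta)\le\theta\,\nu(\fm)$.

Let $Z'$ be a quasi-projective log resolution of $(Z,B_Z)$. By
Lemma~\ref{val}(i), $a\ge\epsilon\,a_{Z',0}$ for some $\epsilon>0$. For
$\lambda m\in\Z$, let $\fa_m\ne0$ be the base ideal of $J_{m,\lambda m}$ on
$Z'$. Apply Step 3 to a general member $F$ of a finite dimensional subspace of
$J_{m,\lambda m}$ with the same base ideal. On a log resolution of $\fa_m$ and
the boundary, the moving part of $(F)$ is smooth and transversal to the other
divisors, and it has coefficient $c/m<1$. Hence some geometric valuation
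$\nu_m$ satisfies
$$
c\,\nu_m(\fa_m)\ge m\,a(\nu_m).
$$

Choose a positive multiple $l$ of $r$ with $\lambda l\in\Z$ and
$l/c-1/\epsilon\ge l$. Let $\fj$ be the asymptotic multiplier ideal of
$\fa_\bullet$ at level $l$ on the smooth variety $Z'$. Thus
$\fj=\mathcal J(Z',\fa_m^{l/m})$ for a sufficiently divisible $m$, and
$\fa_{li}\subseteq\fj^i$ for all $i\ge1$ by subadditivity
\cite[Theorem 11.1.19]{Laz}. For this $m$ and $\nu=\nu_m$, we get
$$
l\,\varphi_\nu(\lambda)\ge\nu(\fj)>\frac lm\nu(\fa_m)-a_{Z',0}(\nu)
\ge\Bigl(\frac lc-\frac1\epsilon\Bigr)a(\nu)\ge l\,a(\nu).
$$
So $\varphi_\nu(\lambda)\ge a(\nu)>0$, and therefore $\nu(\fm)>0$. Since
$\varphi_\nu(0)=0$, a supporting line of $\varphi_\nu$ at $\lambda$ has
positive slope. Rescale $\nu$ so that this slope is $1$. Then
$\varphi_\nu(\theta)\ge a(\nu)+\theta-\lambda$ for all $\theta$, which gives
\eqref{line}.

\medskip
{\em Step 5: Counting weights.}
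Let $v=\nu|_{\C(X)}$ and $\beta=\nu(u)>0$. The center of $v$ on $S$ is $s$. By
Lemma~\ref{val}(ii) and (iii), $v$ is geometric or trivial, and
$a(\nu)\ge a(v)+\beta$.

Consider together the weights of $\nu$ on all the spaces $A^j_m$, $j\ge0$, and
let $\Psi_m$ be the sum of $e^{-\mu/m}$ over these weights $\mu$. Since
$J_{m,k}$ is graded, \eqref{J} and \eqref{line} show that at most
$\binom{n+k}{n+1}$ of them are smaller than $k+m(a(\nu)-\lambda)$. This is the
number of monomials of degree less than $k$ in $n+1$ variables. So the $i$-th
smallest weight is at least $m(a(\nu)-\lambda)$ plus the $i$-th smallest degree
of such a monomial, and
\begin{equation}\label{upper}
\Psi_m\le e^{\lambda-a(\nu)}\,(1-e^{-1/m})^{-n-1}.
\end{equation}

Since $L$ is $\pi$-big, there is $0\ne\sigma\in R_{m_1}$, for some $m_1$, whose
divisor dominates the divisor of zeros of $f$. For $0\le j<q$ the section
$(\sigma z^j)^q=\sigma^qu^j/f^j$ is regular, so $\sigma z^j\in A^j_{m_1}$. Hence
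$$
\sigma z^ju^iR_m\subseteq A_{m+m_1}^{j+qi}\qquad(0\le j<q,\ i\ge0).
$$
The degrees $j+qi$ are distinct. The weights on the left hand side are those of
$v$ on $R_m$, shifted by $\nu(\sigma z^j)+i\beta$. All weights are nonnegative,
so
\begin{equation}\label{lower}
\Psi_{m+m_1}\ge\frac{\Phi_m(v)}{1-e^{-\beta/m}}
\sum_{j=0}^{q-1}e^{-\nu(\sigma z^j)/m}.
\end{equation}
Compare \eqref{upper} with \eqref{lower}, divide by $m^{n+1}$ and let
$m\to\infty$. We obtain
$$
\frac q\beta\,\limsup_{m\to\infty}\frac{\Phi_m(v)}{m^n}
\le e^{\lambda-a(v)-\beta}.
$$
Therefore
$$
q\,\W(X/S,B)\le q\,\W(v)\le\beta e^{-\beta}e^\lambda\le e^{\lambda-1}.
$$
As $c\to1$, the right hand side tends to $e^n$.
\end{proof}

\section{Finite generation criterion}

\begin{thm}\label{level}
Let $\cL$ be saturated at level $q$ with respect to a weak log Fano fibration
$(X/S,B)$, where $q>d(X/S,B)$. Then
$$
\frac{h_q}q\ge\min_{0<j<q}\frac{h_j}j .
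$$
\end{thm}

\begin{proof}
We may assume $\cL_q\ne0$. Given a geometric valuation $w$, pick $f\in\cL_q$
with $w(f)=h_q(w)$, and take $j$ and $g$ from Theorem~\ref{key}. For all
geometric $v$, we have
$$
v(g)+a(v)>\tfrac jq\,v(f)\ge\tfrac jq\,h_q(v).
$$
By saturation, $g\in\bar\cL_j$. Hence $h_j(w)\le w(g)\le\frac jqh_q(w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{moving}]
The varieties $X_q$ and $X$ are proper and birational over $S$, so they have
the same geometric valuations. Suppose that the hypothesis holds for
$q>q_0\ge1$. By Theorem~\ref{level} and induction on $q$, we have
$h_q/q\ge\min_{1\le j\le q_0}h_j/j$ for all $q\ge1$. So Lemma~\ref{finite}
applies. The last assertion is Example~\ref{sharp}(a).
\end{proof}

\begin{exmp}\label{sharp}
Let $X=S=\A^n$, $E=\{x_1=0\}$ and $B_q=(1-\frac1q)E$. The normalized volume of
a smooth point is $n^n$, and passing to a crepant quotient divides it by the
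order of the stabilizer \cite{dFEM,Li,XZ21}. Since $(X,B_q)$ is the quotient of
$\A^n$ by a reflection of order $q$, we have $d(X/S,B_q)=q$.

For $\alpha>0$, let $\cL_i=x_1^{\lceil i\alpha\rceil}\cO(S)$. If $g$ satisfies
the inequalities of Definition~\ref{satdef} for $B_q$, then $g$ is regular
outside $E$, and
\begin{equation}\label{one}
\ord_E(g)+\tfrac1q>\tfrac ji\lceil i\alpha\rceil .
\end{equation}

(a) For $i=q$, both sides of \eqref{one} lie in $\frac1q\Z$. So
$\ord_E(g)\ge\frac jq\lceil q\alpha\rceil\ge j\alpha$, and $g\in\cL_j$. Thus,
for every $q$, $\cL$ is saturated at level $q$ with respect to $B_q$, and
$q\,\W(X/S,B_q)=e^n$. But $\cL$ is not finitely generated if $\alpha$ is
irrational.

(b) Fix $q$ and take $\alpha=1/q$. For every $i$, \eqref{one} gives
$\ord_E(g)\ge j/q$. So $\cL$ is saturated with respect to $B_q$. Since
$h_i(\ord_E)/i>1/q$ for $0<i<q$, the element $x_1\tau^q$ is not integral over
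the subalgebra generated in smaller degrees.
\end{exmp}

A natural way to weaken saturation is to move $B$ towards a log canonical
complement.

\begin{cor}\label{rate}
Let $(X/S,B)$ be a weak log Fano fibration, and let $(X,\Sigma)$ be log
canonical, with $\Sigma\ge0$ and $K+\Sigma\sim_\Q0$. For
$\epsilon\in(0,1]\cap\Q$, put $B_\epsilon=\epsilon B+(1-\epsilon)\Sigma$.
Suppose that for all large $q$, the algebra $\cL$ is saturated at level $q$ with
respect to $B_{\epsilon_q}$, where $q\,\epsilon_q^n>d(X/S,B)$. Then $\cL$ is
finitely generated.
\end{cor}

\begin{proof}
We have $-(K+B_\epsilon)\sim_\Q\epsilon L$ and
$a_{X,B_\epsilon}\ge\epsilon\,a_{X,B}$. So $(X/S,B_\epsilon)$ is a weak log Fano
fibration. Substituting $\epsilon m$ for $m$ in the definition gives
$\W_{B_\epsilon}(v)\ge\epsilon^n\W_B(\epsilon v)$. Hence
$\W(X/S,B_\epsilon)\ge\epsilon^n\W(X/S,B)$, and Theorem~\ref{moving} applies.
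\end{proof}

\begin{exmp}\label{bodies}
Let $S$ be a point, $X=\mathbb P^n$ and $B=0$. Let $\Sigma$ be the toric
boundary, with polytope $P\subset\R^n$. For a convex body $\square$, let
$\cR(\square)$ be the algebra whose part of degree $j$ is spanned by the
monomials with exponent in $j\square$.

Suppose that $g$ satisfies the inequalities of Definition~\ref{satdef} for
$B_\epsilon$. The prime divisors of the torus show that $g$ is a Laurent
polynomial. The toric valuations show that its exponents lie in
$j\square+\epsilon P$. Hence $\cR(\square)$ is saturated at level $q$ with
respect to $B_\epsilon$ whenever
$$
\epsilon\max_{x\in P}\Vert x\Vert<\min_{0<j<q}\delta_j,\qquad
\delta_j=\dist(j\square,\Z^n\setminus j\square).
$$
If $j^{1/n}\delta_j\to\infty$, Corollary~\ref{rate} applies, and $\square$ is a
rational polytope.
\end{exmp}

\begin{exmp}\label{exponent}
For every $\theta>1/n$, we construct a convex body $\square$ such that
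$\inf_jj^\theta\delta_j>0$ and $\cR(\square)$ is not finitely generated. So the
exponents in Corollary~\ref{rate} and Example~\ref{bodies} are optimal.

Fix an integer $p\ge2$. Let $y_0,x_0,\dots,x_{n-1}$ be the standard basis of
$\Z^{n+1}$, with dual basis $\eta_0,\ell_0,\dots,\ell_{n-1}$. Let $\deg$ be the
sum of the coordinates. For $k\ge0$, define
\begin{align*}
x_{k+n}&=x_k+(p-1)y_k,& y_{k+1}&=x_k+py_k,\\
\ell_{k+n}&=p\ell_k-\eta_k,& \eta_{k+1}&=\ell_k-\ell_{k+n}.
\end{align*}
By induction, $y_k,x_k,\dots,x_{k+n-1}$ is a basis of $\Z^{n+1}$, with dual
basis $\eta_k,\ell_k,\dots,\ell_{k+n-1}$. These bases span a decreasing
sequence of cones $\sigma_k$. Put
$$
\Gamma=\{x\in\sigma_0;\ \ell_k(x)\ge0\text{ for all }k\},\qquad
\square=\Gamma\cap\{\deg=1\},
$$
and view $\square$ in $\R^n$ by dropping the first coordinate.

A lattice point outside $\sigma_0$ has distance at least $1$ from $\Gamma$. Let
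$x\in\sigma_0\setminus\Gamma$ be a lattice point, and let $k$ be minimal with
$\ell_{k+n}(x)<0$. Then $\ell_k(x),\dots,\ell_{k+n-1}(x)\ge0$ and
$\eta_k(x)\ge1$. Hence
\begin{equation}\label{cut}
x\in y_k+\sigma_k,\qquad \deg x\ge p^k,\qquad
\dist(x,\Gamma)\ge\Vert\ell_{k+n}\Vert^{-1}.
\end{equation}
We have $\ell_{k+n+1}=\ell_{k+n}+p\ell_{k+1}-\ell_k$, and $\rho=p^{1/n}+2$
satisfies $\rho^{n+1}\ge\rho^n+p\rho+1$. Therefore
$\Vert\ell_k\Vert=O(\rho^k)$. If $p$ is so large that $\rho\le p^\theta$, then
\eqref{cut} gives $\inf_jj^\theta\delta_j>0$.

Each $x_i$ lies in $\Gamma$. Otherwise \eqref{cut} holds for $x=x_i$ and some
$k$, and $k\ge i$ because $\ell_{k+n}\ge0$ on $\sigma_{k+1}$. But then
$\eta_i(x_i)\ge\eta_i(y_k)\ge1$, which is false. In particular $\Gamma$ has
nonempty interior, since $x_0,\dots,x_n$ are linearly independent.

Finally, suppose that $x_i$ is a sum of two lattice points of $\Gamma$. One
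summand is annihilated by $\ell_i,\dots,\ell_{i+n-1}$, so it is a multiple of
$y_i$. It must be zero, because $\ell_{i+n}(y_i)=-1$ and $-y_i\notin\sigma_0$.
Thus the semigroup $\Gamma\cap\Z^{n+1}$ has infinitely many irreducible
elements, and $\cR(\square)$ is not finitely generated.
\end{exmp}

\section{FGA algebras}

\begin{proof}[Proof of Theorem~\ref{main}]
(1) By Theorem~\ref{level} and induction,
$$
\frac{h_i}i\ge h:=\min_{1\le j\le d}\frac{h_j}j\qquad\text{for all }i\ge1.
$$
So Lemma~\ref{finite} applies with $q_0=\lfloor d\rfloor$. The bound is attained
in Example~\ref{sharp}(b).

\medskip
(2) We use the Koszul argument behind Skoda's theorem
(cf.~\cite[Section 9.6]{Laz}). We may assume $\cL\ne\cL_0$. If $i$ is divisible
by $\lfloor d\rfloor!$, then $h_i=ih$. Saturation at such a level $i>j$, together
with $h_j\ge jh$ and $a>0$, gives
\begin{equation}\label{adj}
\bar\cL_j=\{g\in\C(X);\ v(g)+a(v)>jh(v)\text{ for all geometric }v\}
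\qquad(j\ge1).
\end{equation}
Let $f_1,\dots,f_p$ be nonzero generators of the modules $\cL_i$,
$1\le i\le d$, of degrees $d_1,\dots,d_p$. Let $X'$ be a resolution of the
normalization of $X$ in the Galois extension of $\C(X)$ generated by the
$f_i^{1/d_i}$, and let $K_{X'}+B'$ be the pullback of $K+B$. We choose $X'$
projective over $S$, so that $\Supp B'$ has simple normal crossings and the
$f_i^{1/d_i}$ generate an invertible sheaf $\cO(M)$. Then $M$ is globally
generated, and the sections $f_i\in H^0(X',d_iM)$ have no common zero.

Put $\mathcal F_j=\cO_{X'}(\lceil-B'\rceil+jM)$. By Lemma~\ref{val}(i) and (ii),
$H^0(\mathcal F_j)$ is the subspace of $\C(X')$ defined by the inequalities in
\eqref{adj}. So for $j\ge1$ it is stable under the Galois group, with invariant
part $\bar\cL_j$. For $j\ge0$, the sheaf $\mathcal F_j$ has no higher cohomology,
by Kawamata--Viehweg vanishing.

The $f_i$ define an exact Koszul complex $\mathcal K_\bullet$, with
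$$
\mathcal K_l=\bigoplus_{i_1<\dots<i_l}\mathcal F_{j-d_{i_1}-\dots-d_{i_l}} .
$$
Let $j>(n+1)d$. Then $H^l(\mathcal K_{l+1})=0$ for $1\le l\le n$ by the
vanishing above, and for $l>n$ by dimension. Hence
$H^0(\mathcal K_1)\to H^0(\mathcal K_0)$ is onto. Averaging over the Galois group
gives $\bar\cL_j=\sum_if_i\,\bar\cL_{j-d_i}$.

\medskip
(3) We make the finiteness argument of \cite{Amb} quantitative. The constants
$C,C'\ge1$ depend only on $n$. Let $N$ be the lattice of one parameter subgroups
and $M$ its dual. The support $\sigma\subseteq N_\R$ of the fan of $X$ is a
convex cone of dimension $n$. Let $\psi\colon\sigma\to\R$ be the log discrepancy
function. Since $L$ is nef,
$$
U=\{y\in\sigma;\ \psi(y)\le1\}
$$
is a convex body. It contains $0$ and, since $B\ge0$, the primitive generators
of the rays of the fan. The polyhedron of $L$ is
$$
U^*=\{x\in M_\R;\ \langle x,y\rangle\ge-1\text{ for all }y\in U\}.
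$$

{\em Step 1: $\vol U\le Cd$.}
The toric valuation $v_y$ of a rational interior point $y$ of $\sigma$ has
$\W(v_y)=\int_{U^*}e^{-\langle x,y\rangle}dx$. By continuity, this integral is at
least $\W(X/S,B)$ for every interior point $y$. Let $y_0$ be the centroid of $U$.
The map $x\mapsto x/(1+\langle x,y_0\rangle)$ embeds $U^*$ into $(U-y_0)^*$, with
Jacobian
$$
(1+\langle x,y_0\rangle)^{-n-1}\ge e^{-\langle x,(n+1)y_0\rangle}.
$$
So $\vol(U-y_0)^*\ge\W(X/S,B)$. By the Blaschke--Santal\'o inequality \cite{Sch},
$\vol U\cdot\vol(U-y_0)^*$ is at most the squared volume of the unit ball. The
claim follows.

{\em Step 2: The lattices.}
Let $\cL\ne\cL_0$ be as in (3). The following is shown in \cite{Amb} (Section 4,
Theorem 2.6 and the proof of Theorem 2.8). The map to $\Proj(\bar\cL)$ is
determined by the normal fan of a polyhedron $\square$, which is a fan in a
quotient lattice $N_l$ of $N$. There is a chain
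$$
N=N_0\to N_1\to\dots\to N_l,\qquad N_{k+1}=N_k/\Z z_k,
$$
with $z_k$ primitive and $\pm z_k\in CU_k$, where $U_k$ is the image of $U$ in
$(N_k)_\R$. The primitive generators of the rays of the fan lie in $U_l$.

The body $U_k$ has a chord of lattice length $2/C$ in the direction $z_k$. So
$\vol U_{k+1}\le nC\vol U_k$, by Steiner symmetrization. A convex body in $\R^i$
whose lattice points do not lie in a hyperplane contains at most $i!\vol+i$
lattice points \cite{Bli}. By Step 1, each $CU_k$ therefore contains at most $C'd$
lattice points. So there are at most $(n+1)(C'd)^n$ possible quotients $N_l$.

{\em Step 3: The fans.}
Fix $N_l\ne0$, and let $y_1,\dots,y_p$ be the nonzero lattice points of $U_l$,
where $p\le C'd$. Up to translation, $\square$ is given in the dual space of
$(N_l)_\R$ by the inequalities $\langle x,y_i\rangle\ge t_i$, for some
$t\in\R^p$. For each basis $b\subseteq\{y_1,\dots,y_p\}$ of $(N_l)_\R$, let
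$x_b(t)$ be the point where the corresponding inequalities are equalities. The
normal fan is determined by the signs of the linear forms
$$
t\mapsto\langle x_b(t),y_i\rangle-t_i .
$$
There are at most $p^{n+1}$ such forms on $\R^p$, so they have at most
$(2p^{n+1}+1)^p$ sign patterns. Since $d\ge1$, multiplying by the bound of Step 2
gives at most $(2d)^{C_nd}$ maps.
\end{proof}

\begin{exmp}
For the toric surface singularity $X=S$ of type $A_{q-1}$, with $B=0$, we have
$d=q$. Each of its $2^{q-1}$ crepant partial resolutions occurs in
Theorem~\ref{main}(3), by \cite[Theorem 2.6]{Amb}. So the number of maps can be
exponential in $d$.
\end{exmp}

\begin{cor}
Let $D$ be a Weil divisor on a weak log Fano fibration $(X/S,B)$, and let
$d=d(X/S,B)$. Then $\bigoplus_{i\ge0}H^0(X,iD)$ is generated in degrees at most
$(n+1)d$, and is finite over the subalgebra generated in degrees at most $d$.
\end{cor}

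\begin{proof}
Let $\cL$ be this algebra. For a prime divisor $E\subset X$, we have
$h_i(\ord_E)\ge-i\mult_ED$ and $a(\ord_E)\le1$. Hence $\bar\cL=\cL$, and the
inequalities of Definition~\ref{satdef} force $\ord_E(g)\ge-j\mult_ED$. So $\cL$
is saturated, and Theorem~\ref{main} applies.
\end{proof}

This applies to the algebras of klt flips. It also shows that the symbolic Rees
algebra of any divisorial ideal on a klt variety is generated in degrees at most
$(n+1)n^n/\widehat{\vol}$.

\end{document}
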